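\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\OO{{\mathcal O}}
\def\CL{{\mathcal L}}
\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fm{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\def\Qbar{\overline{\QQ}}
\def\rbar{\overline{r}}
\def\rhobar{\overline{\rho}}
\def\<{\langle}
\def\>{\rangle}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ur}{\operatorname{ur}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
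\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Infinitely many non-CM forms of partial weight one]{Infinitely many non-CM Hilbert modular forms of partial weight one over a real quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over $\QQ(\sqrt{13})$ there are infinitely many Hilbert newforms of weight $(1,2)$ without complex multiplication, no two of which are twists of one another.
Thus a single totally real field can carry infinitely many essentially different non-CM forms of partial weight one.  The forms are attached to rational points on a Shimura curve of genus zero.
\end{abstract}

\maketitle

\section{Introduction}

A Hilbert modular form has {\em partial weight one} if some, but not all, of its weights are equal to one.  Hecke characters of CM fields give rise to such forms, and for many years it was a folklore
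question whether there are any others.  Moy and Specter~\cite{MS} found the first example by a computer search; it has weight $(5,1)$ and level $14$ over $\QQ(\sqrt 5)$.  This leaves open the question of whether
such forms are sporadic.  Over a fixed totally real field, can there be infinitely many non-CM newforms of partial weight one, up to twist?

No dimension formula is available in these weights.  To our knowledge, every non-CM example in the literature is obtained from a machine computation, followed by twisting, conjugation and base change.
Galois representations have been attached to forms of partial weight one by Jarvis~\cite{Ja}.  In the opposite direction, the method of Buzzard and Taylor~\cite{BT} for producing forms of weight one from
Galois representations has been extended to {\em parallel} weight one over totally real fields by Kassaei~\cite{Ka}, Sasaki~\cite{Sas}, Pilloni--Stroh~\cite{PS} and others.

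In this paper we answer the question above in the affirmative.  If $f$ is a newform with Satake parameters $\alpha,\beta$ at a prime $\fq$, set $t_f(\fq) = (\alpha+\beta)^2/\alpha\beta$; this quantity is
unchanged by twisting.  Let $t$ denote the function $\tr^2/\det$ on $\PGL_2$.  We prove:

\begin{thm} \label{thm:main}
Over $F = \QQ(\sqrt{13})$ there is an infinite sequence $f_1,f_2,\dots$ of cuspidal newforms of weight $(1,2)$ such that no $f_n$ has CM, and no two of the $f_n$ are twists of one another.

More precisely, for a suitable identification of $\CC$ with $\Qbar_3$, there are continuous surjections $r_n: G_F \rightarrow \PGL_2(\ZZ_3)$ such that $t_{f_n}(\fq) = t(r_n(\Frob_{\fq}))$ for
all but finitely many $\fq$, and such that the product of their reductions $G_F \rightarrow \prod_n \PGL_2(\FF_3)$ is surjective.
\end{thm}

The second assertion implies the first, and indeed implies a little more:

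\begin{cor} \label{cor:bc}
Let $F'$ be a totally real field that is a solvable Galois extension of $\QQ(\sqrt{13})$.  Then there are infinitely many twist classes of non-CM cuspidal newforms of partial weight one over $F'$.
\end{cor}
\begin{proof}
Let $f'_n$ be the base change of $f_n$ to $F'$~\cite{La}.  The zero locus of $t$ has measure zero in every open subgroup of $\PGL_2(\ZZ_3)$.  By the Chebotarev density theorem, at each stage of a cyclic tower
from $F$ to $F'$ the Hecke eigenvalues of the base change therefore vanish only on a set of primes of density zero, so the base change has no nontrivial self-twist.  Hence $f'_n$ is cuspidal and does not have CM.

The image of $G_{F'}$ in $\prod_n \PGL_2(\FF_3)$ is open, so it contains the product of the factors with $n \geq n_0$, for some $n_0$.  If $n > m \geq n_0$, there are thus infinitely many primes $\fq$ of $F'$ such that,
modulo $3$, the element $r_m(\Frob_{\fq})$ is trivial and $r_n(\Frob_{\fq})$ has order two.  For these primes $t_{f'_m}(\fq) \equiv 1$ and $t_{f'_n}(\fq) \equiv 0$ modulo $3$, so $f'_n$ is not a twist of $f'_m$.
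\end{proof}

We emphasize that the two weights of our forms have opposite parity, unlike those of the form in~\cite{MS}.  This is why projective representations appear in the theorem; see~\cite{Pa} and~\cite{DLP} for the general picture in mixed parity.
Our result does {\em not} decide whether a fixed field can carry infinitely many twist classes of non-CM forms of partial weight one whose weights are all odd.

The representations $r_n$ are those that Shimura~\cite{Sh1} attached to points of Shimura curves.  The prime $3$ splits in $F$, and the tower of Shimura curves with level at one prime above $3$ has good reduction at the other.
Thus for a suitable rational point the representation is unramified at one prime above $3$, and resembles the Tate module of an elliptic curve at the other.  We show that such a representation comes from a form of weight $(1,2)$.
As in the work of Wiles, we use the prime $3$ so that residual modularity follows from the Langlands--Tunnell theorem.  Following~\cite{BT}, we construct one $3$-adic eigenform for each eigenvalue of Frobenius at the unramified
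prime.  A linear combination of the two is then shown to be classical by a count of poles along the supersingular locus.

\section{Hilbert modular surfaces} \label{sec:hilbert}

We begin by fixing notation, and recalling what we need about Hilbert modular forms.  We refer to~\cite{Sh2} for the classical theory, and to~\cite{Ra}, \cite{DR} and~\cite{Go} for the geometric theory.

Throughout, $F = \QQ(\sqrt{13})$.  This field has class number one and a fundamental unit of norm $-1$, so every ideal has a totally positive generator and every totally positive unit is a square.
Set $\varpi = 4 + \sqrt{13}$, a totally positive element of norm $3$, and write $3\OO_F = \fp_1\fp_2$ with $\fp_1 = \varpi\OO_F$.  For $\nu \in F$, let $\nu_i$ be the image of $\nu$ in $F_{\fp_i} = \QQ_3$.  In particular
$\varpi_1\varpi_2 = 3$ and $\varpi_2$ is a unit.  For $u \in \ZZ_3^{\times}$ we write $u = \theta(u)\<u\>$, with $\theta(u) = \pm 1$ and $\<u\> \in 1 + 3\ZZ_3$; the square root $\<u\>^{1/2}$ is taken in $1 + 3\ZZ_3$.

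An isomorphism $\Qbar_3 \cong \CC$ identifies the maps $\nu \mapsto \nu_i$ with the two real embeddings of $F$.  The fundamental unit has opposite signs under these embeddings, so we may and do choose the
isomorphism in such a way that
\begin{equation} \label{eq:sign}
\theta(\eta_1) = \sgn(\eta_1) \quad \mbox{for all } \eta \in \OO_F^{\times}.
\end{equation}
We let $\OO$ denote the ring of integers of a finite extension of $\QQ_3$, which we enlarge as needed, with uniformizer $\lambda$ and residue field $\FF$.  Frobenius elements are arithmetic, $\ur(A)$ is the unramified
character taking Frobenius to $A$, and $\epsilon$ is the $3$-adic cyclotomic character, which has Hodge--Tate weight $1$.

Let $N \geq 4$ be an integer prime to $3$, and let $\fm$ be either $N\OO_F$ or $N\fp_1$.  Let $Y_{\fm}$ be the moduli scheme over $\OO$ of principally polarized abelian surfaces $A$ with real multiplication by $\OO_F$,
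together with an $\OO_F$-linear closed immersion into $A$ of the Cartier dual $\mu_{\fm}$ of $\OO_F/\fm$.  It is smooth and quasi-projective, with geometrically irreducible fibers.  Its Hodge bundle
is a sum $\omega_1 \oplus \omega_2$, where $\omega_i$ is the cotangent line of $A[\fp_i^{\infty}]$; the latter is a $3$-divisible group of height two and dimension one.

A modular form of weight $(k_1,k_2)$ and level $\fm$ is a section of $\omega_1^{k_1} \otimes \omega_2^{k_2}$.  It has character $\chi$ if multiplying the level structure by $d \in (\OO_F/\fm)^{\times}$ multiplies the form by $\chi(d)$.
Evaluation at the Tate object gives a $q$-expansion $\sum a_{\nu}q^{\nu}$, indexed by zero and the totally positive $\nu \in \OO_F$.  By the $q$-expansion principle, a form over $\Qbar_3$ whose coefficients lie in $\OO$ is
defined over $\OO$.  Forms with $k_1 \neq k_2$ are cuspidal in characteristic zero.  If $\pi$ is a totally positive prime element not dividing $\fm$, the Hecke operator $T_{\pi}$ replaces $a_{\nu}$ by
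\begin{equation} \label{eq:hecke}
a_{\pi\nu} + \chi(\pi)\pi_1^{k_1-1}\pi_2^{k_2-1} a_{\nu/\pi},
\end{equation}
where $a_{\nu/\pi} = 0$ if $\pi$ does not divide $\nu$.  Suppose that $\chi(\eta) = \sgn(\eta_1)^{k_1}\sgn(\eta_2)^{k_2}$ for all units $\eta$.  Then forms of character $\chi$ over $\CC$ are automorphic forms on $\GL_2$ with central character
of finite order, and $T_{\pi}$ is a multiple of the usual Hecke operator.  A nonzero cusp form on which almost every $T_{\pi}$ acts by a scalar $e_{\pi}$ determines a newform $f$ of the same weight, and
\begin{equation} \label{eq:t}
t_f(\pi\OO_F) = \frac{e_{\pi}^2}{\chi(\pi)\pi_1^{k_1-1}\pi_2^{k_2-1}}.
\end{equation}

Let $g = \sum a_{\nu}q^{\nu}$ be a normalized newform of weight $(k,2)$, with $k \geq 2$ even.  Its character $\psi$ is trivial on units, and we regard it also as a Galois character, by $\psi(\Frob_{\pi}) = \psi(\pi)$.  The number
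\begin{equation} \label{eq:c}
c(\nu\OO_F) = a_{\nu}\nu_1^{1-k/2}
\end{equation}
depends only on the ideal $\nu\OO_F$.  There is a representation $\rho_g: G_F \rightarrow \GL_2(\Qbar_3)$ of determinant $\epsilon\psi$, which is de Rham with Hodge--Tate weights $\{1-k/2,k/2\}$ at $\fp_1$ and $\{0,1\}$ at $\fp_2$, and which
satisfies local-global compatibility at every finite place, including those above $3$; see~\cite{Sai}, \cite{Sk} and the references there.  In particular the conductor of $\rho_g$ is the level of $g$, and $\sum c(\fa)\mathrm{N}\fa^{-s} = L(\rho_g^{\vee},s)$,
where the Euler factors above $3$ are defined using $D_{\mathrm{cris}}$.

Now write $Y$ for $Y_{N\OO_F}$.  Let $h$ be the Hasse invariant of $A[\fp_1^{\infty}]$, a section of $\omega_1^2$ on $Y_{\FF}$.  Its divisor $D$ is reduced.  We set $Y^{\circ} = Y \setminus D$ and $\CL = \omega_1 \otimes \omega_2^2$.
Since $Y$ is smooth with irreducible special fiber, a section of $\CL$ over $Y^{\circ} \otimes \OO/3^j$ is determined by its $q$-expansion.  We call a formal series $\sum b_{\nu}q^{\nu}$ with coefficients in $\OO$ a {\em $\fp_1$-adic form}
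of weight $(1,2)$, level $N$ and character $\chi$ if, for every $j$, its reduction modulo $3^j$ is the $q$-expansion of such a section with character $\chi$.  These series form an $\OO$-module.

\begin{lemma} \label{lem:limit}
Suppose given, for infinitely many $m$, a form $g_m$ of weight $(1+9^m,2)$, level $N\fp_1$ and character $d \mapsto \chi(d)\theta(d_1)$, with coefficients in $\OO$.  If the $q$-expansions of the $g_m$ converge uniformly, then their
limit is a $\fp_1$-adic form of weight $(1,2)$, level $N$ and character $\chi$.
\end{lemma}
\begin{proof}
Modulo $3^j$, the scheme $Y_{N\fp_1}$ is an {\'e}tale double cover of $Y^{\circ}$, whose deck transformation acts by $-1$ on $\mu_{\fp_1}$.  Modulo $3$, the immersion of $\mu_{\fp_1} \cong \mu_3$ into $A$ gives a nowhere vanishing section $z$ of $\omega_1$,
with $q$-expansion $1$, which changes sign under the deck transformation.  For $m \geq j$, the $9^m$th power of a local lift of $z$ is independent of the lift modulo $3^j$.  These powers therefore glue to a trivialization
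of $\omega_1^{9^m}$ modulo $3^j$, which again has $q$-expansion $1$ and changes sign.  The quotient of $g_m$ by this trivialization is an invariant section of $\CL$, so descends to $Y^{\circ} \otimes \OO/3^j$.  For $m$ large it has
the required $q$-expansion.
\end{proof}

The next result is our criterion for a $\fp_1$-adic form to be classical.  It takes the place of the analytic continuation argument of~\cite{BT}.  The integrality of the Hecke operator at $p$ in weight one is well known in similar settings
(see~\cite{DW}), and the effect of such operators on poles along the supersingular locus is used systematically in~\cite{BP}.

\begin{prop} \label{prop:classical}
Let $f = \sum b_{\nu}q^{\nu}$ be a $\fp_1$-adic form of weight $(1,2)$, level $N$ and character $\chi$.  Suppose that there is an $e \in \OO$ such that
$$b_{\varpi\nu} + \chi(\varpi)\varpi_2\, b_{\nu/\varpi} = e\, b_{\nu}$$
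for all $\nu$.  Then $f$ is a modular form of weight $(1,2)$, level $N$ and character $\chi$.
\end{prop}
\begin{proof}
We first construct $T_{\varpi}$ integrally.  Let $Y_0$ classify points $A$ of $Y$ together with a finite flat subgroup $C \subset A[\fp_1]$ of order $3$, and let $\phi: A \rightarrow A/C$ be the quotient map.  We give $A/C$ the induced
level structure, and the principal polarization whose pullback is $\varpi$ times that of $A$.  This defines maps $s_1,s_2: Y_0 \rightarrow Y$, sending $(A,C)$ to $A$ and to $A/C$ respectively.  Both are finite and flat, and the sets $s_1^{-1}(D)$ and
$s_2^{-1}(D)$ are equal.  Composing $\phi^*: s_2^*\CL \rightarrow s_1^*\CL$ with the trace of $s_1$ gives a map of vector bundles $s_{1*}s_2^*\CL \rightarrow \CL$.

Over the $3$-adic completion of $Y^{\circ}$, the scheme $Y_0$ is the disjoint union of the locus where $C$ is multiplicative and the locus where $C$ is {\'e}tale.  In characteristic $3$, the map $\phi^*$ kills $\omega_1$ on the first locus, and $s_1$ is
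purely inseparable of degree $3$ on the second, so has trace zero.  Everything is defined over $\ZZ_3$, and $Y^{\circ}_{\FF}$ is dense in the reduced scheme $Y_{\FF}$, so our map of vector bundles is divisible by $3$.  Let $T$ be the operator
obtained by dividing it by $3$.  It takes a section of $\CL$ over an open set $W$ to a section over any open set $W'$ with $s_1^{-1}(W') \subset s_2^{-1}(W)$, and likewise modulo any power of $\lambda$.

On the Tate object, the three {\'e}tale subgroups contribute $3\sum b_{\varpi\nu}q^{\nu}$ to the trace, and the subgroup $\mu_{\fp_1}$ contributes $\chi(\varpi)\varpi_1\varpi_2^2\sum b_{\nu}q^{\varpi\nu}$.  Thus $T$ acts on the $q$-expansions of
sections with character $\chi$ by the formula~\eqref{eq:hecke}, and our hypothesis says that $Tf = ef$ on $Y^{\circ} \otimes \OO/\lambda^j$ for every $j$.

Let $P$ be the semilocalization of $\CL$ at the generic points of $D$.  As $s_1$ and $s_2$ are finite, a point of $Y_0$ lies over a generic point of $D$ under $s_1$ if and only if it does so under $s_2$.  Hence $T$ acts on $P$.
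Choose an element $u$ of the corresponding semilocal ring whose reduction modulo $\lambda$ is an equation for $D$.  Then $T$ also acts on the modules of polar parts
$$Q_j = (P/\lambda^j)[1/u] \,/\, (P/\lambda^j).$$
We claim that $T - e$ is injective on each $Q_j$.  Since $\lambda,u$ is a regular sequence, $Q_j$ has a $T$-stable filtration whose graded pieces are isomorphic to $Q_1$, so we may assume that $j = 1$.

The elements of $(P/\lambda)[1/u]$ are the rational sections of $\CL$ on $Y_{\FF}$.  For a nonzero such section $\xi$, let $n(\xi) \in \ZZ$ be the largest of its orders of pole along the components of $D$.  On rational sections we have $T = U + V$,
where $U$ and $V$ are the contributions of the {\'e}tale and multiplicative loci.

Let $\Phi: Y_{\FF} \rightarrow Y_{\FF}$ be the homeomorphism that divides $A$ by the kernel of Frobenius on $A[\fp_1^{\infty}]$.  It replaces $A[\fp_1^{\infty}]$ by its Frobenius twist and leaves $A[\fp_2^{\infty}]$ unchanged.  Hence
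$\Phi^*\omega_1 \cong \omega_1^3$, $\Phi^*\omega_2 \cong \omega_2$, and $\Phi^*D = 3D$.  On the multiplicative locus, $\phi^*/3$ acts on $\omega_1$ as a unit times the inverse of pullback by Verschiebung, and the latter is multiplication by $h$.
Thus $V\xi$ is a nonzero constant multiple of $h^{-1}\Phi^*\xi$, and
$$n(V\xi) = 3n(\xi) + 1.$$
On the {\'e}tale locus $s_2$ is an isomorphism, and $\Phi' = s_1 \circ s_2^{-1}$ agrees with $\Phi$ up to a change of level structure.  So $\Phi'^*u$ vanishes to order three along $D$, and the projection formula gives $U(\Phi'^*u \cdot \xi) = u\, U\xi$.

Suppose now that $n = n(\xi) \geq 1$.  The section $\xi' = (\Phi'^*u)^n\xi$ lies in $P/\lambda$.  Therefore $T\xi'$ has no poles along $D$, and $V\xi'$ has at most simple poles.  It follows that $u^n U\xi = T\xi' - V\xi'$ has at most simple poles.
Both $U\xi$ and $e\xi$ thus have poles of order at most $n+1 < 3n+1$, and so $n((T-e)\xi) = 3n+1$.  This proves the claim.

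By the claim, $f$ modulo $\lambda^j$ is regular at the generic points of $D$.  As $Y \otimes \OO/\lambda^j$ is Cohen--Macaulay, it extends to the whole of this scheme, and by the Koecher principle it extends further to a toroidal compactification.
These extensions are compatible as $j$ varies, so the theorem on formal functions shows that $f$ is a section of $\CL$ over $Y$.
\end{proof}

\section{Modularity in weight $(1,2)$} \label{sec:modularity}

For a homomorphism $r$ with values in $\PGL_2(\ZZ_3)$, we write $\rbar$ for its reduction, with values in $\PGL_2(\FF_3) \cong S_4$.  The purpose of this section is to prove:

\begin{thm} \label{thm:modularity}
Let $r: G_F \rightarrow \PGL_2(\ZZ_3)$ be continuous and unramified at all but finitely many places, with $\rbar$ surjective.  Suppose that:
\begin{enumerate}
\item at each real place, $r$ is nontrivial on complex conjugation;
\item $r$ is unramified at $\fp_1$, and $\rbar(\Frob_{\fp_1})$ has order two;
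\item the restriction of $r$ to $G_{F_{\fp_2}}$ has a crystalline lift to $\GL_2$ with Hodge--Tate weights $\{0,1\}$, and the extension of $F_{\fp_2}$ cut out by $\rbar$ contains $\sqrt{-1}$.
\end{enumerate}
Then there is a cuspidal newform $f$ of weight $(1,2)$ with $t_f(\fq) = t(r(\Frob_{\fq}))$ for all but finitely many $\fq$.
\end{thm}

We will use two results about representations of regular weight.  In both, $\rhobar: G_F \rightarrow \GL_2(\FF)$ is totally odd and modular, and its restriction to $G_{F(\zeta_3)}$ is absolutely irreducible.

\begin{enumerate}
\item[(A)] Fix a finite set $S$ of places, a character $\psi$ of finite order, and an inertial type at each place above $3$.  Consider the deformations of $\rhobar$ that have determinant $\epsilon\psi$, are unramified outside $S$, and are potentially
Barsotti--Tate of the given types above $3$, the local conditions being defined by the reduced $\OO$-flat lifting rings.  Then the universal deformation ring is finite over $\OO$.  (See~\cite[\S 3]{Ge} and~\cite[\S 6]{Sn}, which build on~\cite{Ki3}.)
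\item[(B)] Suppose that at neither place above $3$ is $\rhobar$ a twist of an extension of the trivial character by the mod $3$ cyclotomic character.  Let $\rho'$ be a lift of $\rhobar$ that is unramified almost everywhere, and that at each place above $3$
has distinct Hodge--Tate weights and becomes semistable over an abelian extension.  Then $\rho'$ comes from a Hilbert modular form.  (This is Kisin's theorem~\cite[\S 2.2]{Ki4}, with the corrections in~\cite{GK}; it applies because $3$ splits in $F$.
See~\cite{Tu} for a version without the local restrictions.)
\end{enumerate}

Let $r$ be as in the theorem.  Our first task is to choose a lift of $r$ to $\GL_2$.  By Tate's theorem that $H^2(G_F,\QQ/\ZZ)$ vanishes (see~\cite{Pa}), $r$ has a lift with values in $\mu_n \cdot \SL_2(\Qbar_3)$ for some $n$.  This lift is unramified almost everywhere,
since its image has an open subgroup meeting $\mu_n$ trivially.  Let $\rho$ be its twist by $\<\epsilon\>^{1/2}$.  On inertia at $\fp_1$, the representation $\rho \otimes \<\epsilon\>^{-1/2}$ is a scalar character of finite order.  At $\fp_2$, the representation $\rho$ is
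a twist of the crystalline lift in (3), and comparing determinants shows that the twisting character has finite order on inertia.  There is a finite order character of $G_F$ that agrees with these two characters on the respective inertia
groups~\cite[Lemma 4.1.1]{CHT}.  Twisting by its inverse, we obtain a lift $\rho: G_F \rightarrow \GL_2(\OO)$ of $r$ such that:
\begin{itemize}
\item $\det \rho = \epsilon\psi$, with $\psi$ of finite order;
\item $\rho \otimes \<\epsilon\>^{-1/2}$ is unramified at $\fp_1$;
\item $\rho$ is crystalline at $\fp_2$, with Hodge--Tate weights $\{0,1\}$.
\end{itemize}

By (1), $\rho$ is totally odd, so $\psi$ is totally even.  The character $\psi$ is unramified at $\fp_2$, and agrees with $\theta \circ \epsilon$ on inertia at $\fp_1$.  As a Dirichlet character it is therefore given by
$$\psi(d) = \chi(d)\theta(d_1),$$
where $\chi$ has conductor prime to $3$.  Since $\psi$ is trivial on units, \eqref{eq:sign} shows that $\chi(\eta) = \sgn(\eta_1)$ for every unit $\eta$.

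Let $A$ and $A'$ be the eigenvalues of $\Frob_{\fp_1}$ on $\rho \otimes \<\epsilon\>^{-1/2}$.  By (2) we have $A' \equiv -A$ modulo $\lambda$.  The determinant of $\rho \otimes \<\epsilon\>^{-1/2}$ is $\psi \cdot (\theta \circ \epsilon)$, which is the Dirichlet character
$d \mapsto \chi(d)\theta(d_2)$.  Hence
\begin{equation} \label{eq:AA}
AA' = \chi(\varpi)\theta(\varpi_2).
\end{equation}

The reduction $\rhobar$ has projective image $S_4$.  It is therefore absolutely irreducible on $G_{F(\zeta_3)}$, and it is modular by the theorem of Langlands and Tunnell (\cite{La}, \cite{Tun}).  It also satisfies the local hypothesis of (B).  This is clear at
$\fp_1$, where $\rhobar$ is unramified.  If it failed at $\fp_2$, the only quadratic extension of $F_{\fp_2}$ in the field cut out by $\rbar$ would be $\QQ_3(\sqrt{-3})$, contrary to (3).

Let $S$ consist of the real places, the places above $3$, and the places where $\rho$ is ramified.  Set $k_m = 1 + 9^m$.  The integers $1 - k_m/2$ are even and tend to $1/2$ in $\ZZ_3$, so that
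\begin{equation} \label{eq:limit}
u^{1-k_m/2} \longrightarrow \<u\>^{1/2}, \quad \mbox{uniformly for } u \in \ZZ_3^{\times}.
\end{equation}
We approximate $\rho$ by modular representations of these weights.  The argument combines a lower bound for the dimension of a deformation ring with a finiteness statement, in the manner of Khare and Wintenberger~\cite{KW}.

\begin{lemma} \label{lem:approx}
After enlarging $\OO$, there are, for infinitely many $m$, newforms $g_m$ of weight $(k_m,2)$ and character $\psi$ with the following properties:
\begin{enumerate}
\item the $\rho_{g_m}$ take values in $\GL_2(\OO)$, are unramified outside $S$, and converge uniformly to $\rho$;
\item $\rho_{g_m}$ is crystalline at $\fp_2$;
\item at $\fp_1$, the representation $\rho_{g_m}$ has a quotient $\epsilon^{1-k_m/2}\ur(A_m)$, and $A_m \rightarrow A$.
\end{enumerate}
The same holds with $A'$ in place of $A$.
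\end{lemma}
\begin{proof}
Let $R$ be the universal ring for deformations of $\rhobar$ that have determinant $\epsilon\psi$, are unramified outside $S$, and satisfy the following local conditions.  At a real place we take all lifts; the lifting ring has relative dimension $2$ over $\OO$.
At a finite place of $S$ prime to $3$ we take the maximal reduced $\OO$-flat quotient of the lifting ring, which has pure relative dimension $3$~\cite[\S 2]{Ge}.  At $\fp_2$ we take the crystalline lifting ring with Hodge--Tate weights $\{0,1\}$, which has pure relative dimension $4$~\cite{Ki2}.

At $\fp_1$ we take the lifts that admit a free rank one quotient $\delta$ lifting the reduction of $\ur(A)$.  Such a quotient is unique, because $A \not\equiv A'$.  The ratio of the two characters in $\rhobar$ is unramified, and hence is not the mod $3$ cyclotomic character, so
its $H^2$ vanishes.  A lift is thus given by a free choice of $\delta$ (two parameters), a cocycle (two parameters), and a line (one parameter).  The lifting ring is accordingly formally smooth of relative dimension $5$, and its quotient on which $\delta$ is
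unramified is formally smooth of relative dimension $4$.

Let $R^{\mathrm{loc}}$ be the completed tensor product of these local rings; it is equidimensional of relative dimension $3|S| + 1$.  The framed version of $R$ is a power series ring over $R$ in $4|S|-1$ variables.  By~\cite[\S 4.1]{Ki1} it is also, for some $a \geq 0$,
the quotient of a power series ring over $R^{\mathrm{loc}}$ in $a + |S| - 1$ variables by $a$ relations.  Every irreducible component of $\Spec R$ therefore has dimension at least
$$1 + (3|S|+1) + (|S|-1) - (4|S|-1) = 2.$$

The restriction of the universal character $\delta$ to inertia factors through $\<\epsilon\>$, and makes $R$ an algebra over $\Lambda = \OO[[1+3\ZZ_3]]$.  For $w \in \ZZ_3$, let $\kappa_w: \Lambda \rightarrow \OO$ be the point corresponding to $\<\epsilon\>^w$.
Suppose that $w = 1-k/2$ is an even integer, with $k \geq 2$.  A characteristic zero lift at $\fp_1$ lying over $\kappa_w$ is, on inertia, an extension of $\epsilon^{1-k/2}$ by $(\theta \circ \epsilon)\epsilon^{k/2}$.  Since the subrepresentation has the larger weight,
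this extension is de Rham; it is then potentially crystalline, of inertial type $1 \oplus (\theta \circ \epsilon)$.

Taking $k = 2$, and recalling that the fiber of the local ring over $\kappa_0$ is formally smooth, we see that $R \otimes_{\Lambda,\kappa_0} \OO$ is a quotient of one of the rings in (A).  So it is finite over $\OO$, and by Nakayama's lemma $R$ is finite over $\Lambda$.

The representation $\rho$ gives a point $x$ of $\Spec R$ over $\kappa_{1/2}$.  Let $R'$ be the quotient of $R$ by a minimal prime contained in the kernel of $x$.  It is a domain, finite over $\Lambda$ and of dimension at least two, so it contains $\Lambda$.
Choose $y \in R'$ whose value at $x$ differs from its values at the finitely many other $\Qbar_3$-points of $R'$ over $\kappa_{1/2}$.  As $\Lambda$ is normal, $\Lambda[y]$ is the quotient of a polynomial ring over $\Lambda$ by a monic polynomial.
By continuity of roots, the specializations of this polynomial at $\kappa_{1-k_m/2}$ have roots $y_m$ converging to $y(x)$.  Since $R'$ is finite over $\Lambda[y]$, there is a $\Qbar_3$-point $x_m$ of $R'$ over $\kappa_{1-k_m/2}$ with $y(x_m) = y_m$.

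The $x_m$ have bounded degree over $\QQ_3$, so after enlarging $\OO$ they all take values in $\OO$.  By compactness a subsequence converges.  Its limit lies over $\kappa_{1/2}$ and gives $y$ the value $y(x)$, so it is $x$.  The representations corresponding
to this subsequence are modular by (B).  Their determinant and Hodge--Tate weights show that they have the form $\rho_{g_m}$, with $g_m$ of weight $(k_m,2)$ and character $\psi$.  The stated properties follow from the definition of $R$ and the convergence of $x_m$ to $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modularity}]
Let $g_m = \sum a_{\nu}(m)q^{\nu}$ be the normalized newforms that Lemma~\ref{lem:approx} provides for $A$.  The level of $g_m$ is exactly divisible by $\fp_1$, and is prime to $\fp_2$.  Its other factors are bounded, because away from $3$ all lifts of $\rhobar$
have the same Swan conductor.  So there is an integer $N \geq 4$ prime to $3$, depending only on $\rhobar$ and $S$, such that deleting from $g_m$ the terms with $\nu$ not coprime to $N$ leaves a form of level $N\fp_1$ and character $\psi$.  We take $N$ to be divisible
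by all the finite places of $S$ that are prime to $3$.

We compute the limits of the remaining coefficients, using \eqref{eq:c}, \eqref{eq:limit} and local-global compatibility.  If $\eta$ is a totally positive unit, then $a_{\eta}(m) \rightarrow \<\eta_1\>^{-1/2}$.  If $\pi$ is a totally positive prime element not dividing $3N$, then
$$a_{\pi}(m) \longrightarrow e_{\pi} := \<\pi_1\>^{-1/2}\tr \rho(\Frob_{\pi}).$$
If $\pi$ generates $\fp_2$, the same holds with the trace of Frobenius on $D_{\mathrm{cris}}(\rho^{\vee})$ in place of $\tr \rho(\Frob_{\pi})$.  Indeed, the weights $\{0,1\}$ lie in the Fontaine--Laffaille range, so that modulo $\lambda^j$ this trace depends only on the
representation modulo $\lambda^j$.  In both cases the factor appearing in~\eqref{eq:hecke} satisfies
$$\psi(\pi)\pi_1^{k_m-1}\pi_2 \longrightarrow \chi(\pi)\pi_2.$$
Finally, at $\fp_1$ the space $D_{\mathrm{cris}}(\rho_{g_m}^{\vee})$ is a line on which Frobenius acts by $3^{1-k_m/2}A_m$.  Hence
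$$a_{\varpi}(m) = A_m\varpi_2^{1-k_m/2} \longrightarrow \alpha := A\<\varpi_2\>^{1/2},$$
and $a_{\varpi\nu}(m) = a_{\varpi}(m)a_{\nu}(m)$ for all $\nu$.

All of these limits are uniform, and by the Hecke relations every coefficient with $\nu$ coprime to $N$ is a polynomial over $\ZZ$ in the quantities just considered.  By Lemma~\ref{lem:limit}, we obtain a $\fp_1$-adic form of weight $(1,2)$, level $N$ and character $\chi$ of the shape
$$f_{\alpha} = \sum_{i \geq 0} \alpha^i \sum_{(\nu,N\varpi) = 1} b_{\nu}q^{\varpi^i\nu}.$$
Here $b_1 = 1$, and the $b_{\nu}$ depend only on $\rho$ and not on the choice of $A$.  The eigenvalue $A'$ gives in the same way a form $f_{\beta}$ with the same $b_{\nu}$, where $\beta = A'\<\varpi_2\>^{1/2}$.

Since $\alpha - \beta$ is a unit, the series
$$f = \frac{\alpha f_{\alpha} - \beta f_{\beta}}{\alpha - \beta} = \sum_{i \geq 0} \frac{\alpha^{i+1} - \beta^{i+1}}{\alpha - \beta} \sum_{(\nu,N\varpi) = 1} b_{\nu}q^{\varpi^i\nu}$$
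is again a $\fp_1$-adic form.  Writing $b_{\nu}$ now for all of its coefficients, we have $b_{\varpi\nu} + \alpha\beta\, b_{\nu/\varpi} = (\alpha+\beta)b_{\nu}$.  But $\alpha\beta = \chi(\varpi)\varpi_2$ by~\eqref{eq:AA}, so Proposition~\ref{prop:classical}
shows that $f$ is a classical form of weight $(1,2)$.  It is nonzero and cuspidal, and passing to the limit in the Hecke relations for $g_m$ gives $T_{\pi}f = e_{\pi}f$ for $\pi$ not dividing $3N$.  By~\eqref{eq:t}, the associated newform satisfies
$$t_f(\pi\OO_F) = \frac{(\tr \rho(\Frob_{\pi}))^2}{\chi(\pi)\<\pi_1\>\pi_2} = \frac{(\tr \rho(\Frob_{\pi}))^2}{\psi(\pi)\pi_1\pi_2} = t(r(\Frob_{\pi})),$$
as required.
\end{proof}

\section{The Shimura curve of discriminant $2$} \label{sec:curve}

We now produce representations to which Theorem~\ref{thm:modularity} applies.  The prime $2$ is inert in $F$.  Let $B$ be the quaternion algebra over $F$ ramified at $2$ and at one real place.  The field $F(i)$, where $i^2 = -1$, embeds in $B$, and we choose a maximal order $\OO_B$
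containing $i$.  For a compact open subgroup $U$ of $(B \otimes_F \AA_F^{\infty})^{\times}$, let $M_U$ be the canonical model over $F$ of the Shimura curve of level $U$.  It is smooth and projective, but need not be geometrically connected.

We need two facts from Carayol~\cite{Ca}.  Let $v$ be $\fp_1$ or $\fp_2$, and let $U = \GL_2(\ZZ_3) \times U^v$, with $U^v$ sufficiently small.
\begin{enumerate}
\item[(C)] The curve $M_U$ has a smooth proper model over $\OO_{F,v}$, and the maps obtained by shrinking $U^v$ extend to finite {\'e}tale maps of these models.
\item[(D)] Over the inverse limit of these models there is a $3$-divisible group of height two and dimension one.  The Tate module of its generic fiber is the local system attached to the $\GL_2(\ZZ_3)$-cover given by adding level at $v$.
\end{enumerate}
Note that $U^v$ includes the level at the other prime above $3$.

Let $K$ be the group generated by $(\AA_F^{\infty})^{\times}$, $\hat\OO_B^{\times}$ and $B_2^{\times}$.  If $U$ is a normal subgroup of $K$, then the finite group $K/F^{\times}U$ acts on $M_U$, on the right and generically freely, and the quotient $X$ is independent of $U$.
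Since $F$ has narrow class number one, $X$ is geometrically connected.  Its complex points are the quotient of the upper half plane by a Fuchsian group $\Gamma$, consisting of the elements of $B^{\times} \cap K$ of totally positive norm, modulo $F^{\times}$.

\begin{lemma} \label{lem:genus}
The curve $X$ has genus zero, and has exactly one elliptic point $x_0$ of order four.  In particular $x_0$ is defined over $F$, and $X \cong \PP^1_F$.
\end{lemma}
\begin{proof}
Let $\Gamma^1 \subset \Gamma$ be the image of the units of $\OO_B$ of norm one.  The element $1+i$ has norm $2$, and has order four modulo $F^{\times}$.  Any element of $B^{\times} \cap K$ becomes a unit of $\OO_B$ after multiplication by a scalar and a power of $1+i$, and
totally positive units of $F$ are squares.  So $\Gamma^1$ has index two in $\Gamma$, and the other coset is represented by $1+i$.

A nontrivial element of finite order in $\Gamma^1$ has order two or three.  The second case does not occur, since $2$ splits in $F(\zeta_3)$.  Suppose that the curve attached to $\Gamma^1$ has genus $\gamma$ and has $n$ elliptic points.  As $\zeta_F(-1) = 1/6$, Shimizu's area
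formula (see~\cite[Chapter 39]{Vo}) reads
$$2\gamma - 2 + \frac{n}{2} = (4-1)\,\zeta_F(-1) = \frac{1}{2}.$$
Thus $(\gamma,n)$ is $(1,1)$ or $(0,5)$.  The element $1+i$ acts on this curve as an involution fixing an elliptic point, so in either case the quotient $X$ has genus zero.  The elliptic points of order four on $X$ correspond to the elliptic points fixed by the involution.
There is exactly one of these: this is clear in the first case, and in the second their number is odd and at most two.

Finally, for $U$ small, $x_0$ is the only point over which $M_U \rightarrow X$ has ramification index four, so it is defined over $F$.
\end{proof}

The kernel of the map $K \rightarrow \PGL_2(\OO_F/\fp_2^n)$ defines a Galois cover $X_n \rightarrow X$ over $F$, with group $\PGL_2(\ZZ/3^n)$.  It is {\'e}tale over the complement $X^{\circ}$ of the elliptic points.  The geometric monodromy group of this tower is the closure
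of $\Gamma$ in $\PGL_2(\ZZ_3)$.  This closure contains the image of $\SL_2(\ZZ_3)$ by strong approximation, and it contains $1+i$, whose determinant $2$ is not a square.  It is therefore all of $\PGL_2(\ZZ_3)$.  For any extension $L$ of $F$ and any $x \in X^{\circ}(L)$,
the fiber of the tower over $x$ gives a homomorphism
$$r_x: G_L \rightarrow \PGL_2(\ZZ_3),$$
well defined up to conjugacy.

If $x \in X^{\circ}(F)$, then $r_x$ is unramified almost everywhere.  To see this, take $U$ small and such that $M_U$ covers $X_1$.  The pullback of the tower to $M_U$ is {\'e}tale, and on each geometric component its monodromy is an open pro-$3$ subgroup of $\PGL_2(\ZZ_3)$.
For almost all places $v$, the curve $M_U$ has good reduction and $x$ lifts to $M_U(F_v^{\mathrm{ur}})$.  If moreover $v$ is prime to $3$, inertia at $v$ acts trivially on the maximal pro-$3$ quotient of the geometric fundamental group based at this lift.  Its image under $r_x$ then
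centralizes an open subgroup of $\PGL_2(\ZZ_3)$, and so is trivial.

\begin{lemma} \label{lem:local}
Let $v$ be a real place of $F$ or a place above $3$.  There is a nonempty open subset $\Omega_v$ of $X^{\circ}(F_v)$ such that, for all $x \in \Omega_v$, the homomorphism $r_x$ satisfies the condition at $v$ in Theorem~\ref{thm:modularity}.
\end{lemma}
\begin{proof}
Let $W \rightarrow X$ be either $X_1$ or a cover $M_U$ with $U$ small and normal in $K$.  Let $H$ be its Galois group, and let $w \in W(\overline{F}_v)$ be a point over $x_0$.  The stabilizer $I$ of $w$ in $H$ is cyclic of order four; for $X_1$ this holds because
the kernel of $\PGL_2(\ZZ_3) \rightarrow \PGL_2(\FF_3)$ is a pro-$3$ group.  We make two observations.

First, $I$ acts on the tangent line at $w$ through an isomorphism $I \cong \mu_4$, and the action of $H$ is defined over $F$.  Hence if $\sigma \in G_{F_v}$ and $\sigma(w) = w\tau$ with $\tau \in H$, then $\tau$ normalizes $I$, and acts on it as $\sigma$ acts on $\mu_4$.
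Note also that an element of $S_4$ that inverts an element of order four must have order two.

Second, suppose that $\varphi: G_{F_v} \rightarrow H$ is a homomorphism with $\sigma(w) = w\varphi(\sigma)$ for all $\sigma$.  The points $y \in W(\overline{F}_v)$ that satisfy $\sigma(y) = y\varphi(\sigma)$ for all $\sigma$ are the $F_v$-points of a twist of $W$,
which is a smooth curve containing $w$.  The images of those $y$ at which $W \rightarrow X$ is {\'e}tale therefore form an open subset $\Omega(\varphi)$ of $X^{\circ}(F_v)$, with $x_0$ in its closure.

If $v$ is real, take $W = X_1$, and choose $\tau$ so that $w\tau$ is the complex conjugate of $w$.  Then $\tau$ inverts $I$, so has order two.  Let $\varphi$ send complex conjugation to $\tau$.  For $x \in \Omega(\varphi)$ the homomorphism $\rbar_x$ is conjugate to $\varphi$, so
we may take $\Omega_v = \Omega(\varphi)$.

If $v$ divides $3$, take $W = M_U$, with $U$ as in (C) and normal in $K$.  When $v = \fp_1$ we also choose $U$ so that $W$ covers $X_1$.  The components of $W$ have genus at least two, so $H$ acts on its smooth model.  Since $I$ has order prime to $3$, its fixed
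locus in this model is smooth and proper over $\OO_{F,v}$, and $w$ is an isolated point of the generic fiber of this locus.  Thus $w$ is defined over $F_v^{\mathrm{ur}}$.  Choose $\tau$ with $\Frob_v(w) = w\tau$, and let $\varphi$ be the unramified homomorphism sending $\Frob_v$ to $\tau$.
Every $x \in \Omega(\varphi)$ lifts to $W(F_v^{\mathrm{ur}})$.  By properness and (C), it then lifts to a point of the inverse limit of the integral models, with values in the ring of integers of $F_v^{\mathrm{ur}}$.

When $v = \fp_1$, the generic fiber of this inverse limit covers every $X_n$, so $r_x$ is unramified.  Moreover $\rbar_x(\Frob_v)$ is conjugate to the image of $\tau$ in $S_4$.  This image inverts an element of order four, since $\Frob_v$ inverts $\mu_4$, and so it has order two.  We may again take $\Omega_v = \Omega(\varphi)$.

When $v = \fp_2$, (D) shows that the restriction of $r_x$ to inertia has a crystalline lift $\rho_0$ to $\GL_2(\ZZ_3)$, with Hodge--Tate weights $\{0,1\}$ and determinant $\epsilon$.  Choose a Frobenius element $\sigma$, and a lift $s \in \GL_2(\ZZ_3)$ of $r_x(\sigma)$.
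Then $\gamma \mapsto s^{-1}\rho_0(\sigma\gamma\sigma^{-1})s$ is another crystalline lift with the same determinant.  It is therefore the twist of $\rho_0$ by a character of inertia of order at most two, and this character is trivial because both lifts are crystalline.
Hence $\rho_0$ extends, by $\sigma \mapsto s$, to a crystalline lift of $r_x$.

It remains to arrange the second part of condition (3).  If $x$ is close enough to $x_0$, then a point $y$ of $X_1$ over $x$ is close to a unique point over $x_0$.  An element of $G_{F_v}$ fixing $y$ also fixes this point, and so, by our first observation, it acts trivially on $\mu_4$.
Thus the field cut out by $\rbar_x$ contains $\sqrt{-1}$, and we take for $\Omega_v$ the intersection of $\Omega(\varphi)$ with a small neighborhood of $x_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}} \label{sec:main}

We construct points $x_1,x_2,\dots$ of $X^{\circ}(F)$ inductively.  Given $x_1,\dots,x_{n-1}$, let $L$ be the compositum of $F$ and the fields cut out by $\rbar_{x_1},\dots,\rbar_{x_{n-1}}$.

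The group $\PGL_2(\ZZ_3)$ has an open Frattini subgroup.  So there is an integer $j$ such that no proper closed subgroup of $\PGL_2(\ZZ_3)$ surjects onto $\PGL_2(\ZZ/3^j)$; see~\cite[\S 10.6]{Se}.  The curve $X_j$ is geometrically connected, and $X \cong \PP^1_F$ by Lemma~\ref{lem:genus}.
Hilbert's irreducibility theorem therefore shows that $r_x(G_L) = \PGL_2(\ZZ_3)$ for all $x \in X^{\circ}(F)$ outside a thin set.  The complement of a thin subset of $\PP^1(F)$ is dense in the product of the $\PP^1(F_v)$ over any finite set of places~\cite{Ek}.  We may thus choose
$x_n$ outside this thin set, and inside all four of the sets $\Omega_v$ of Lemma~\ref{lem:local}.

Set $r_n = r_{x_n}$.  Each $r_n$ is surjective.  By construction the product of $\rbar_1,\dots,\rbar_n$ is surjective for every $n$, and hence by compactness so is the product of all the $\rbar_n$.  Each $r_n$ satisfies the hypotheses of Theorem~\ref{thm:modularity}, which provides a
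cuspidal newform $f_n$ of weight $(1,2)$ with $t_{f_n}(\fq) = t(r_n(\Frob_{\fq}))$ for almost all $\fq$.  This is the second assertion of Theorem~\ref{thm:main}.  The proof of Corollary~\ref{cor:bc} uses only this assertion, and with $F' = F$ and $n_0 = 1$ it shows that the $f_n$
do not have CM and lie in distinct twist classes. \qed

\begin{rem}
Each $r_n$ has open image, and yet is unramified at one of the two primes above $3$.  This is the projective form of the behavior that Moy and Specter~\cite{MS} single out as the expected hallmark of a non-CM form of partial weight one.  Here it is accounted for by the good reduction at $\fp_1$ of the tower $(X_n)$.
\end{rem}

\end{document}
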